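# The Memory Cost of Exploration: Tight Bounds for Bandits and Experts against Adaptive Adversaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A learner with $S$ bits of memory plays one of $n$ arms in each of $T$ rounds and reads $q$ rewards per round. An adversary chooses the rewards in $k$ batches, adapting to past play between batches. For $\operatorname{polylog}(nT)\le S\le cn$ and all $q$ and $k$, we show that the minimax regret is
$$\widetilde\Theta\left(\min\left\{T,\ \sqrt{\frac{nT}{\min\{q,S\}}\cdot\max\Big\{1,\frac kS\Big\}}\right\}\right).$$
This closes the polynomial gap left by Peng and Rubinstein for experts against an adaptive adversary. For bandits it shows that optimal exploration needs memory proportional to the number of times the environment reacts, up to $n$. Against a fully adaptive adversary, any sublinear regret needs $\Omega(n)$ bits.

## 1. Introduction

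Assadi and Wang [1] asked how much memory optimal exploration requires. For coins with fixed biases, they showed that one stored coin suffices. Later work found that polylogarithmic memory suffices even for arbitrary rewards, provided they are fixed in advance. Many uses of online learning, such as learning in games, involve environments that react to the learner. We determine the memory cost at every level of such adaptivity, and for every amount of feedback from bandit to full information.

### Model and result

There are $n\ge4$ arms and $T=kd$ rounds, divided into $k$ batches of $d$ rounds. Before each batch, the adversary sees the arms played so far and fixes the batch's reward vectors $g_t\in[0,1]^n$. Thus $k=1$ is the *oblivious* adversary and $k=T$ is the usual *adaptive* adversary.

In round $t$ the learner plays an arm $a_t$ and then reads the rewards of at most $q$ arms, including $a_t$. The extra reads are free and hidden from the adversary. Thus $q=1$ is the *bandit* problem and $q=n$ is the *experts* problem.

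The learner keeps $S$ bits between rounds. It knows the parameters and the round number, has private coins, and may compute freely within a round. Its regret is
$$\mathbb E\Big[\max_i\sum_t g_t(i)-\sum_t g_t(a_t)\Big].$$
Let $R^*$ be the minimax regret, and put
$$R=\min\left\{T,\ \sqrt{\frac{nT}{\min\{q,S\}}\cdot\max\Big\{1,\frac kS\Big\}}\right\}.$$

**Theorem 1.** There are absolute constants $c,C>0$ such that, for all $n,T,q,k$:

- **(a)** If $1\le S\le cn$, then $R^*\ge cR$.
- **(b)** If $\log^C(nT)\le S\le n$, then $R^*\le R\log^C(nT)$.

Some upper limit on $S$ is necessary. With $\widetilde O(n)$ bits one can keep a weight for every arm and obtain the classical rate $\widetilde O(\sqrt{nT/q})$ [2, 13].

### Previous results

*Oblivious adversary.* For experts, the tradeoff is $\widetilde\Theta(\sqrt{nT/S})$. The lower bound is due to Srinivas, Woodruff, Xu and Zhou [15], and the upper bound to Peng and Rubinstein [10], following Peng and Zhang [11]. For bandits, after progress in [17, 4, 5], Xing et al. [16] recently obtained regret $\widetilde O(\sqrt{nT})$ with polylogarithmic memory.

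*Adaptive adversary.* For experts, Peng and Rubinstein [10] obtained regret $\widetilde O(\max\{\sqrt{nT/S},\sqrt n\,T/S\})$. So $\widetilde O(\sqrt n/\delta)$ bits suffice for regret $\delta T$ over long horizons. Their lower bound is $\widetilde\Omega(\sqrt{n/\delta})$ bits. To our knowledge, this was also the best memory lower bound for bandits against an adaptive adversary.

### What is new

Theorem 1 recovers these bounds and has the following new consequences.

1. **The adaptive experts tradeoff is settled.** For small $\delta$ and long horizons, regret $\delta T$ takes $\widetilde\Theta(\min\{n,\sqrt n/\delta\})$ bits. With $q$ reads per round it takes
$$\widetilde\Theta\big(\min\{n,\ \sqrt n/\delta+n/(q\delta^2)\}\big).$$
2. **Adaptive bandits need linear memory.** With at most $cn$ bits, the regret is $\Omega(T)$. This is an exponential separation from the oblivious case.
3. **Every intermediate level of adaptivity is settled.** For example, when $T\ge nk$, bandit regret $\widetilde O(\sqrt{nT})$ takes $\widetilde\Theta(\min\{k,n\})$ bits.

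The proofs use only textbook inequalities, but several ideas come from earlier work. Attacking recently played members of a hidden set, and analysing candidates that do not influence the algorithm, come from [10]. Keeping a candidate until it exhausts its earned credit echoes [1]. Dyadic time intervals are standard [6]. A related notion of bounded adaptivity for streaming appears in [12].

## 2. The lower bound

Put $r=\min\{q,S\}$. Our adversaries are randomized, so by averaging we may fix the learner's coins. Then $a_t$ is a function of $t$ and the memory state. Information is measured in nats.

The first lemma is a standard type of data-processing bound; compare [3, 14].

**Lemma 2.** Let $X\in\{0,1\}^n$ have independent coordinates, and let $A$ be the set of coordinates with mean $1/2$. Let $Y\in\{0,1\}^S$ be computed by reading at most $q$ coordinates of $X$, possibly adaptively. Let $P$ be the law of $Y$, and let $P_i$ be its law when the mean of $X_i$ is raised by $\varepsilon\le1/4$. Then
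$$\sum_{i\in A}\mathrm{KL}(P\|P_i)\le6\varepsilon^2r.$$

*Proof.* Let $m_i(y)=\mathbb E[2X_i-1\mid Y=y]$. Then $P_i(y)/P(y)=1+2\varepsilon m_i(y)$ and $\mathbb E m_i=0$. Since $-\ln(1+u)\le-u+u^2$ for $|u|\le1/2$, we get $\mathrm{KL}(P\|P_i)\le4\varepsilon^2\mathbb E m_i^2$.

Pinsker's inequality and independence give
$$\sum_{i\in A}\mathbb E m_i^2\le2\sum_i I(X_i;Y)\le2S\ln2.$$
Conditioning on the sequence of reads and applying Jensen's inequality gives $\mathbb E m_i^2\le\Pr(i\text{ is read})$. So the same sum is also at most $q$. ∎

### Few batches

Give a uniformly random arm Bernoulli rewards of mean $1/2+\varepsilon$, and give all other arms fair coins. Take $\varepsilon=\min\{1/4,\sqrt{n/(48rT)}\}$.

By Lemma 2, the chain rule and Pinsker's inequality, the sequence of memory states is on average within total variation distance $\sqrt{3\varepsilon^2rT/n}\le1/4$ of its law under fair coins. The good arm is therefore played in an expected fraction at most $1/n+1/4$ of the rounds. The regret is at least $\varepsilon T/2$. This proves part (a) when $k<600S$.

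### Many batches

Let $L=600S\le k$ and $p=8L/n$. Choose $c$ so that $p\le1/600$, and set
$$\varepsilon=\min\{1/4,\ (3600\,prd)^{-1/2}\}.$$

The adversary first draws independent bits $\sigma_i\sim\mathrm{Bernoulli}(p)$. Arm $i$ is *special* if $\sigma_i=1$. It then plays $\lfloor k/L\rfloor$ phases of $L$ batches, and uses fair coins in any remaining batches.

- At the start of a phase, it erases all marks and draws fresh fair bits $Z_i$.
- In each batch, arm $i$ is *biased* if $\sigma_iZ_i=1$ and $i$ is unmarked. Rewards are independent Bernoulli variables, with mean $1/2+\varepsilon$ for biased arms and $1/2$ for the others.
- After each batch, it marks the arm played in a uniformly random round of that batch.

Fix a phase, and let $F$ be the number of arms with $\sigma_iZ_i=1$ that get marked. The learner's expected reward in the phase exceeds $Ld/2$ by exactly $\varepsilon d\,\mathbb EF$.

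By Chebyshev's inequality, there are at least $4L$ special arms with probability at least $1/2$. In that case, a uniformly random special arm stays biased throughout a given phase with probability at least $1/2-1/4$. Use one such arm as the comparator for the whole game, or arm 1 if none is special. Its expected excess is at least $\varepsilon dL/8$ per phase.

It suffices to prove
$$\mathbb EF\le L/16. \tag{1}$$
Indeed, the regret is then at least $\varepsilon T/32=\Omega(\min\{T,\sqrt{nTk/(rS)}\})$.

The difficulty is that the state $Y$ at the start of the phase may depend arbitrarily on $\sigma$. The fresh bits $Z$ let us control this dependence one arm at a time.

*Proof of (1).* Let $W_i=(Z_j,\sigma_jZ_j)_{j\ne i}$, and let $\mu_i^a$ be the law of $(W_i,Y)$ given $\sigma_i=a$. Define $P_i^{ab}$ by drawing $(W_i,Y)$ from $\mu_i^a$ and running the phase with $\sigma_iZ_i$ set to $b$. This law records $W_i$, all memory states and all marks. The true law given $Z_i=1$ and $\sigma_i=a$ is $P_i^{aa}$.

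Let $E_i$ be the event that $i$ gets marked. The distance $h(P,P')=\|\sqrt P-\sqrt{P'}\|_2$ satisfies $h^2\le\mathrm{KL}$ and $|\sqrt{P(E)}-\sqrt{P'(E)}|\le h(P,P')$. The triangle inequality through $P_i^{01}$ gives
$$P_i^{11}(E_i)\le3\Big[P_i^{00}(E_i)+\mathrm{KL}(P_i^{00}\|P_i^{01})+h^2(\mu_i^0,\mu_i^1)\Big]. \tag{2}$$
We sum each term over $i$.

*First term.* At most $L$ arms get marked, and $\Pr(Z_i=1,\sigma_i=0)\ge1/4$. Hence $\sum_iP_i^{00}(E_i)\le4L$.

*Second term.* Apply the chain rule over the $Ld$ rounds. The marking steps contribute nothing, and neither do rounds in which $i$ is already marked. Weighting by $\Pr(Z_i=1,\sigma_i=0)$ turns the sum over $i$ into an expectation under the true law, where Lemma 2 applies in every round. Hence
$$\sum_i\mathrm{KL}(P_i^{00}\|P_i^{01})\le24\varepsilon^2rLd.$$

*Third term.* For every fixed $z\subseteq[n]$, independence of the $\sigma_i$ gives
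$$\sum_{i\notin z}I(\sigma_i;Y\mid\sigma_z)\le I(\sigma;Y\mid\sigma_z)\le S.$$
Average over uniform $z$. Since $Z$ is independent of $(\sigma,Y)$, this yields $\sum_iI(\sigma_i;Y\mid W_i)\le2S$. Also $\sigma_i$ is independent of $W_i$. So, with $\bar\mu_i=p\mu_i^1+(1-p)\mu_i^0$,
$$I(\sigma_i;Y\mid W_i)=p\,\mathrm{KL}(\mu_i^1\|\bar\mu_i)+(1-p)\mathrm{KL}(\mu_i^0\|\bar\mu_i)\ge\tfrac p2h^2(\mu_i^0,\mu_i^1).$$
Hence $\sum_ih^2(\mu_i^0,\mu_i^1)\le4S/p$.

Substituting into (2),
$$\mathbb EF=\frac p2\sum_iP_i^{11}(E_i)\le6pL+36p\varepsilon^2rLd+6S\le\frac{3L}{100}.$$
This proves (1) and Theorem 1(a). ∎

## 3. Preliminaries for the upper bound

Let $\lambda$ be an even integer of size $C_0\log(nT)$, for a large constant $C_0$. From now on $\widetilde O$ hides powers of $\lambda$. We say *with overwhelming probability* (w.o.p.) when the failure probability is at most $(nT\lambda)^{O(1)}e^{-\lambda}$. All such failures together add at most 1 to the regret.

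If a stated capacity is exceeded, the learner *aborts* and plays arm 1 thereafter. Guarantees refer to the run up to an abort, and we show that w.o.p. none occurs. Real counters are stored to $O(\lambda)$ bits. Their rounding errors total at most $e^{-\lambda}$ and are absorbed by the slack in the inequalities that use them.

Assume $S\ge\lambda^{20}$, and set
$$Q=\max\Big\{1,\Big\lfloor\frac{\min\{q,S\}}{\lambda^{20}}\Big\rfloor\Big\},\qquad K=\min\Big\{k,\Big\lfloor\frac S{\lambda^{20}}\Big\rfloor\Big\},\qquad\varepsilon=\sqrt{\frac n{QKd}}.$$
It suffices to prove regret $\widetilde O(\varepsilon T)$, so assume $\varepsilon\le1$. Also set
$$M=\lambda^{10},\qquad P=\lambda^{12},\qquad\theta=\lambda^{14}/\varepsilon,\qquad H=11\lambda\theta.$$

The learner restarts after every *epoch* of $K$ batches. Let $\bar g_t$ be its expected reward given the past and $g_t$. We will show that, w.o.p., in every epoch and for every arm $i$,
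$$\sum_{t\in\text{epoch}}(g_t(i)-\bar g_t)\le\widetilde O\Big(\varepsilon Kd+\frac n{Q\varepsilon}\Big)=\widetilde O(\varepsilon Kd). \tag{3}$$
Summing over at most $2k/K$ epochs proves Theorem 1(b).

### A master algorithm

The following subroutine combines familiar ideas: individual learning rates [7], fixed share [8] and implicit exploration [9].

A *master* holds a changing, nonempty set of *options*. In round $t$, option $x$ recommends a distribution over arms, determined by the past, with expected reward $u_t(x)$. It has a fixed rate $\eta_x\le\rho:=\varepsilon/12$ and an integer weight $w_x$, equal to 1 on entry. The master's distribution is $p_t\propto w$, and its *value* is $v_t=\sum_xp_t(x)u_t(x)$.

Each round is an update round with a fixed probability $\pi\ge1/3$, independently of the past. In an update round the master receives:

- a loss $\ell\in[0,1]$ with conditional mean $1-v_t$;
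- for each option, an estimate $\hat\ell_x\ge0$ with conditional mean $1-u_t(x)$ and second moment at most $1/o_t(x)$.

It then sets
$$w_x\leftarrow\lceil w_x(1-2\rho\eta_x)F_x\rceil,\qquad F_x=\frac{1+\eta_x\ell}{1+\eta_x\hat\ell_x}.$$

**Lemma 3.** Suppose that $\sum_xp_t(x)\eta_x/o_t(x)\le\rho$ always holds, and that the number of options and all $1/\eta_x$ are $(nT\lambda)^{O(1)}$. Then w.o.p. all weights stay at most $e^\lambda$, and for every option $x$ and interval $J$ during which it is present,
$$\sum_{t\in J}(u_t(x)-v_t)\le6\lambda/\eta_x+\varepsilon|J|.$$

*Proof.* Write $\eta=\eta_x$ and $r_t=u_t(x)-v_t$. For $a,b\ge0$ we have $\frac{1+a}{1+b}\le1+a-b+b^2$. In an update round, therefore,
$$\mathbb EF_x\le1+\eta r_t+\eta^2/o_t(x),\qquad\mathbb EF_x^{-1}\le1-\eta r_t+\eta^2.$$
The first bound gives
$$\mathbb E[(1-2\rho\eta)F_x]\le1+\eta\big(r_t+\eta/o_t(x)-\rho\big).$$
The $p_t$-average of the expression in parentheses is nonpositive. So the expectation of $\sum_xw_x/\eta_x$ increases only through rounding and new options, and it stays $(nT\lambda)^{O(1)}$. Markov's inequality proves the weight bound.

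Put $F_x=1$ outside update rounds. Since weights lie in $[1,e^\lambda]$,
$$\sum_J\ln F_x\le\lambda+3\rho\eta|J|.$$
The product of the factors $F_x^{-1}\exp(\pi\eta r_t-\eta^2)$ is a supermartingale. So w.o.p., for all $x$ and $J$,
$$\pi\eta\sum_Jr_t\le\lambda+\eta^2|J|+\sum_J\ln F_x\le2\lambda+4\rho\eta|J|.$$
Divide by $\pi\eta$. ∎

## 4. Exploring within one batch

Within a batch the rewards are fixed. We give a procedure that ends the batch with at most $M$ *survivors*. An arm that keeps beating the master is likely to become one.

Repeatedly halve the batch, as evenly as possible, to form a binary tree of intervals called *blocks*. The tree has at most $\lambda/2$ levels, and every interval is a disjoint union of at most $\lambda$ blocks. The procedure uses a master with values $v_t$, which always has arm 1 as an option.

1. At the start of each block of length at least $\theta$, create $\mathrm{Poisson}(Q)$ *candidates*, each with an independent uniform arm. During that block they are called its *probes*.
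2. Each candidate $x$ keeps an estimate $\hat c_x$ of $\sum(g_t(x)-v_t-2\varepsilon)$ since its birth. Drop it as soon as $\hat c_x<-2H$.
3. At the end of its block, a probe becomes a *token* if $\hat c_x\ge9\theta$. Otherwise drop it.
4. A candidate is *eligible* for a block $I$ if it is a probe of $I$. If $I$ is a right child, the live tokens born in the subtree of its left sibling are also eligible. At the start of $I$, *activate* each eligible candidate independently with probability $1/\lambda$. Its arm is then an option of the master throughout $I$, even if the candidate is dropped.

The survivors are the arms of the tokens alive at the end of the batch. Abort if a block has more than $\lambda Q$ probes or there are more than $M$ tokens.

Write
$$G_J(x)=\sum_{t\in J}g_t(x),\qquad e_J(x)=\sum_{t\in J}(g_t(x)-v_t-\varepsilon).$$
Sections 5 and 6 implement the procedure with three properties.

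- **(A)** W.o.p., $e_J(x)\le\theta$ whenever $x$ is activated for $I$ and $J\subseteq I$ is an interval.
- **(B)** W.o.p., every $\hat c_x$ always has error at most $\theta+\varepsilon\cdot(\text{age of }x)$.
- **(C)** Candidates that are never activated do not influence the master. Precisely, one can first generate the run without them, using randomness independent of them, and then add them without changing any $v_t$ before an abort.

By (B), every token has $e\ge8\theta$ on its birth block. Also, every candidate has $e\ge-3H$ since its birth, up to and including the round in which it is dropped.

**Lemma 4.** W.o.p. the procedure does not abort.

The idea is that many successful new tokens make the master gain enough to exhaust the credit of old ones.

*Proof.* The bound on probes is a Poisson tail bound. For tokens we use two sampling facts.

First, for each block $I$, call the $\lambda^2$ eligible candidates with largest $G_I$ *exceptional*, or all of them if there are fewer. The ranking is fixed before the activation coins are tossed. So w.o.p., if any eligible candidate is not exceptional, some exceptional candidate $f$ is activated. Then (A) gives
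$$e_I(x)\le e_I(f)\le\theta\quad\text{for every nonexceptional eligible }x. \tag{4}$$

Second, let $h\le T$ range over the numbers $8\theta\cdot2^j$, $j\ge0$. For an arm $a$, call $I$ *$(a,h)$-rich* if some eligible $x$ has $G_I(x)\ge G_I(a)+h/2$. Call it *$(a,h)$-paid* if such an $x$ is activated. Given the past, a rich block is paid with probability at least $1/\lambda$. By a Chernoff bound, w.o.p. the following holds for every $a$, $h$, subtree and level: if $4\lambda^3$ blocks on that level of the subtree are rich, then at least $\lambda^2$ are paid.

Consider a token born in the subtree of a block $J$ and alive at the end of $J$. Its life so far is partitioned into at most $\lambda$ blocks for which it was eligible. Its *height* is the maximum of $e_I$ over these blocks, and is at least $8\theta$. Let $N_h(J)$ count such tokens with height in $[h,2h)$. For $J$ with children $J^-$ and $J^+$, we claim
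$$N_h(J)\le\max\{N_h(J^-),N_h(J^+)\}+5\lambda^6. \tag{5}$$

By (4), at most $\lambda^2$ probes of $J$ itself become tokens. Also by (4), a token from $J^-$ that is not exceptional for $J^+$ keeps its height. This proves (5) when $N_h(J^+)<4\lambda^6$.

Suppose instead that $N_h(J^+)\ge4\lambda^6$. It is enough to show that no token $x$ from $J^-$ with height in $[h,2h)$ lives through $J^+$ unless it is exceptional for $J^+$. Take such a nonexceptional $x$, and let $f$ be the activated candidate in (4) for $J^+$.

Each token counted by $N_h(J^+)$ has $e_I\ge h$ on some block $I\subseteq J^+$ for which it is eligible. By (4) it is exceptional there. So there are at least $4\lambda^4$ such blocks, and at least $4\lambda^3$ lie on one level. They are $(f,h)$-rich, because $e_I(f)\le\theta$ by (A). Hence $J^+$ contains $\lambda^2$ disjoint $(f,h)$-paid blocks.

On a paid block, (A) gives $e_I(f)\le\theta-h/2$. On each of the at most $\lambda^2+1$ remaining intervals of $J^+$, it gives $e(f)\le\theta$. Therefore
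$$e_{J^+}(x)\le e_{J^+}(f)\le\theta+\lambda^2(2\theta-h/2)\le\theta-\lambda^2h/4.$$
Before $J^+$, the token had accumulated at most $2\lambda h$. Its total would now be below $-3H$, so it has been dropped. This proves (5).

Leaves have $N_h\le\lambda^2$, so induction gives $N_h(J)\le5\lambda^7$. There are at most $\lambda$ height classes. At any time, every token was born within one of at most $\lambda$ maximal completed blocks. The number of tokens is therefore at most $5\lambda^9\le M$. The argument uses only completed blocks, so it also applies at the first moment the capacity could be exceeded. ∎

For a batch $b$, put
$$X_b(i)=\sum_{t\in b}(g_t(i)-v_t-3\varepsilon).$$

**Lemma 5.** W.o.p. the following holds for every arm $i$ and every sequence of consecutive batches. If $i$ is a survivor in none of them except possibly the last, then
$$\sum_b(X_b(i)-H)_+\le8MHn/Q.$$

*Proof.* Fix $i$ and one batch, and condition on the past and on the batch's rewards. For $0\le t\le d$, let $D(t)$ be the sum of $g(i)-v-3\varepsilon$ over the first $t$ rounds. Call a block $(s,t]$ *good* if
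$$D(t)-D(s)\ge10\theta\quad\text{and}\quad D(u)\ge D(s)-H\text{ for all }u\ge s.$$
By (B), a probe with arm $i$ born in a good block lives to the end of the batch.

There are at least $(X_b(i)-H)_+/H$ good blocks. To see this, take any integer $j\ge0$ with $(j+1)H\le D(d)$. Let $s_j$ be the last time with $D\le jH$, and let $t_j$ be the first later time with $D>(j+1)H-1$. Increments are at most 1, so $D\le(j+1)H$ on $[s_j,t_j]$, and the intervals $(s_j,t_j]$ are disjoint. Split $(s_j,t_j]$ into at most $\lambda$ blocks. One of them gains at least $(H-1)/\lambda\ge10\theta$. It is good because $D>jH$ after $s_j$.

Now toss $\lambda/2$ activation coins for each candidate at its birth. Call it a *ghost* if its arm is $i$ and all its coins say not to activate. By Poisson thinning, the numbers of ghosts in the blocks that receive probes are independent Poisson variables of mean at least $Q/(2n)$. They are also independent of all other candidates.

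Using (C), generate the run without ghosts first. Let $N$ be its number of good blocks and $Z$ the number of ghosts born in those blocks. Set both to zero if that run aborts. Given that run, $Z$ is Poisson with mean at least $NQ/(2n)$. Hence
$$\mathbb E\exp\big(NQ/(4n)-Z\big)\le1.$$

Let $s_b(i)$ count the final tokens with arm $i$. Let $\mathcal G_b$ be the event that the batch has no abort and satisfies the error bound in (B). On $\mathcal G_b$ we have $Z\le s_b(i)$ and $N\ge(X_b(i)-H)_+/H$. Thus
$$\mathbb E\left[\mathbf 1_{\mathcal G_b}\exp\Big(\frac{Q\,(X_b(i)-H)_+}{4nH}-s_b(i)\Big)\ \middle|\ \text{past}\right]\le1.$$
Multiply over batches and apply Markov's inequality and a union bound. W.o.p. every $\mathcal G_b$ holds, and for every sequence of consecutive batches,
$$\sum_b(X_b(i)-H)_+\le\frac{4nH}Q\Big(\lambda+\sum_bs_b(i)\Big).$$
Under the lemma's hypothesis, $\sum_bs_b(i)\le M$. ∎

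## 5. Bandit feedback

Suppose $q<\lambda^{20}$, so that $Q=1$. The learner reads only the arm it plays.

### The learner

Run the procedure of Section 4 in each batch, keeping the same master throughout the epoch. Arm 1 and activated options have rate $\eta=\varepsilon/P$. After each batch, its survivors become *permanent* options of rate $\eta/K$ for the rest of the epoch.

Testing candidates now costs reward. To recover that cost we run a *second master*, with values $v'_t$. Its options are the first master and the arms of the current probes, all with rate $\eta$. It never influences the first master or the candidates.

Give each token the test rate $\tau_x=1/P$, and each probe of a block $I$ the rate $\tau_x=\min\{1,\varepsilon^2|I|\}/P$. Each round takes exactly one of the following actions.

- With probability $1/3$, play from the first master and update it.
- With probability $1/3$, play from the second master and update it.
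- For each candidate $x$, with probability $\tau_x$, play its arm and add $g_t(a_t)/\tau_x$ to $\hat c_x$.
- For each candidate $x$, with probability $\tau_x$, play from the first master and subtract $g_t(a_t)/\tau_x$ from $\hat c_x$.
- Otherwise the round is *idle*: play from the first master without updating it.

Every $\hat c_x$ also decreases by $2\varepsilon$ each round. There are at most $2M$ candidates, so the test probabilities sum to less than $1/3$. The memory is $O(KM\lambda+M\lambda^2)\le S$ bits.

### Properties (A)–(C)

Both masters use the observed loss $\ell$ and the estimates $\hat\ell_x=\ell\,\mathbf 1[x\text{ drawn}]/p_t(x)$, so $o_t=p_t$. The condition of Lemma 3 becomes $\sum_x\eta_x\le\rho$. It holds because there are at most $2\lambda M$ activated options, $KM$ permanent options and $\lambda^2$ probes. Since $6\lambda/\eta\le\theta$, property (A) follows.

The random increment $\xi$ of $\hat c_x$ has mean $g_t(x)-v_t$, absolute value at most $1/\tau_x$, and second moment at most $2/\tau_x$. Take $\alpha=\varepsilon/(2P)\le\tau_x$. Then
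$$\mathbb Ee^{\pm\alpha\xi}\le\exp(\pm\alpha\mathbb E\xi+2\alpha^2/\tau_x).$$
Over a candidate's life, $\sum1/\tau_x\le P(\text{age}+\varepsilon^{-2})$. So w.o.p. its error is at most $2\lambda P/\varepsilon+\varepsilon\cdot\text{age}+1/\varepsilon$. This proves (B).

For (C), generate the run without the designated candidates, and place their tests in its idle rounds with the prescribed probabilities. The first master and all other candidates are unchanged.

### Paying for the tests

We have
$$\bar g_t=v_t+\tfrac13(v'_t-v_t)+\sum_x\tau_x(g_t(x)-v_t). \tag{6}$$
Let $y_x$ and $y'_x$ be the sums of $g_t(x)-v_t$ while $x$ is a probe and a token, respectively. By the remarks after (C), $y_x\ge-3H$ and $y_x+y'_x\ge-3H$. If $x$ becomes a token, then $y_x\ge8\theta$.

A probe of $I$ costs at most $3H\varepsilon^2|I|/P$ in the last term of (6). Over the epoch, these costs total $\widetilde O(\varepsilon Kd)$.

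A token costs at most $(y_x+3H)/P\le6\lambda y_x/P$. Let $A$ be the sum of $y_x$ over all tokens of the epoch. Their total cost is at most $6\lambda A/P$.

Group the tokens by the level of their birth block and their index among its probes. There are at most $\lambda^2$ groups, and the birth blocks within a group are disjoint. Some group has $\sum y_x\ge A/\lambda^2$. Apply Lemma 3 to the second master, comparing it with these probes on their blocks and with the first master in between. This gives
$$\sum_t(v'_t-v_t)\ge\sum_{x\in\text{group}}(y_x-2\theta)-\theta-\varepsilon Kd\ge\frac A{2\lambda^2}-\theta-\varepsilon Kd.$$
Since $1/(6\lambda^2)\ge6\lambda/P$, the second master pays for the tokens. Therefore
$$\sum_t\bar g_t\ge\sum_tv_t-\widetilde O(\varepsilon Kd+1/\varepsilon). \tag{7}$$

### Regret

Fix an arm $i$. Consider the batches up to and including the first one it survives, or the whole epoch if it never survives. On these, Lemma 5 gives
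$$\sum(g_t(i)-v_t)\le3\varepsilon Kd+KH+8MHn.$$
Afterwards $i$ is permanent, and Lemma 3 bounds the remaining sum by $K\theta+\varepsilon Kd$. Since $K\le n$, these bounds and (7) prove (3). ∎

## 6. Many reads per round

Suppose $q\ge\lambda^{20}$. The term $KH$ above is now too large when $K\gg n/Q$: an arm might gain a little in every batch without ever surviving one. We catch such arms with hidden *scouts*, and reveal only polylogarithmically many scouts per batch. The next inequality shows that so few are enough.

**Lemma 6.** Let $B\ge2$, let $s\ge8B$ be an integer, and let $U_0,\dots,U_s$ be i.i.d. real random variables. Put
$$\Delta=U_0-\ln\Big(\frac1s\sum_{j=1}^se^{U_j}\Big).$$
Then $\mathbb E\exp(\min\{\Delta/B,1\})\le1$.

*Proof.* Put $a=1/B$ and $y=e^\Delta$. By symmetry, $y/(s+y)=e^{U_0}/\sum_{j=0}^se^{U_j}$ has mean $1/(s+1)$. Hence
$$\phi(y)=1+a(s+1)\frac{y-1}{s+y}$$
has mean 1. It suffices to show $\phi(y)\ge\min\{y^a,e\}$.

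The function $\phi(y)-y^a$ vanishes at 1. Its derivative has the sign of
$$\psi(y)=y^{(1-a)/2}-\frac{s+y}{s+1}.$$
For $y\le1$, the AM–GM inequality gives $y^{(1-a)/2}\le y^{1/(s+1)}\le(s+y)/(s+1)$, so $\psi\le0$. On $[1,s]$, the function $\psi$ is concave, with $\psi(1)=0$ and $\psi(s)\ge s^{1/4}-2\ge0$, so $\psi\ge0$. Thus $\phi(y)\ge y^a$ for $y\le s$.

For $y\ge s$, we have $\phi(y)\ge\phi(s)\ge1+as/4\ge3>e$. ∎

### The learner

Put $B=2\varepsilon H$ and $s=\lceil8B\rceil=O(\lambda^{15})$. Write $G_b(i)$ for the reward of arm $i$ in batch $b$. The learner has four parts. Only the last one plays; the others run on free reads.

**Exploration within a batch.** Run the procedure of Section 4 with a fresh master in each batch. Read every candidate and option in every round, and update the master with exact losses and rate $\rho$. Lemma 3 with $o_t=1$ gives (A), while (B) and (C) are immediate. Let $V_b=\sum_{t\in b}v_t$.

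**Scouts.** Form a balanced binary tree over the epoch's batches, and call its intervals *windows*. Each window has $\mathrm{Poisson}(Q)$ scouts with independent uniform arms, present during that window. One dummy scout with arm 1 is always present. Each scout has a score, initially 0, and weight $\exp(\text{score}/(2H))$. At the start of each batch, draw $s$ present scouts $x_1,\dots,x_s$ independently, in proportion to their weights.

**The batch learner.** During the batch, run exponential weights with rate $\varepsilon$ over the drawn scouts and the exploration master. Give prior mass $\varepsilon^2/4$ to the master, and divide the rest equally among the $s$ draws. Let $Y_b$ be the sum over the batch of this mixture's expected rewards.

For a prior $\nu$, the standard exponential-weights bound is $Y_b\ge\varepsilon^{-1}\ln\sum_j\nu_je^{\varepsilon G_j}-\varepsilon d/8$, where $G_j$ is the total reward of component $j$. It gives
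$$Y_b\ge V_b-\theta-\varepsilon d,\qquad Y_b\ge\frac1\varepsilon\ln\Big(\frac1s\sum_{j=1}^se^{\varepsilon G_b(x_j)}\Big)-\varepsilon d. \tag{8}$$
For every arm define
$$z_b(i)=\min\{G_b(i)-Y_b-4\varepsilon d,\ 2H\}.$$
After the batch, add $z_b(x)$ to the score of each present scout $x$.

**The playing master.** This master plays and updates in every round. One option is the batch learner, with rate $\rho$ and exactly known loss. After each batch, its survivors and the arms of its drawn scouts become permanent options for the rest of the epoch.

Permanent options have rate $\rho o$, where $o=\min\{1,Q/K\}$. In each round, choose $\min\{Q,K\}$ of the $K$ batch indices uniformly, and read the permanent options added after those batches. Each is read with probability $o$, so Lemma 3 applies with importance-weighted losses.

W.o.p. each window has at most $\lambda Q$ scouts. The learner then makes at most $Q\lambda^{20}\le q$ reads per round and stores $O((Q+K)\lambda^{17})\le S$ bits. We analyse it without a cap on scouts, which changes the run only on this failure event.

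### Scouts catch arms that gain slowly

Condition on the past and on a batch's rewards. Apply Lemma 6 to $U_j=\varepsilon G_b(x_j)$, where $x_0$ is one more independent draw. By the second bound in (8),
$$\mathbb E\exp\big(z_b(x_0)/(2H)\big)\le1.$$
So a batch does not increase the expected total weight of the scouts. That expectation is therefore at most $1+2KQ$, a bound on the expected number of scouts created. By Markov's inequality,
$$\text{w.o.p. every score stays below }2\lambda H. \tag{9}$$

Fix an arm $i$. Let $b^*$ be the first batch after which it becomes permanent, or the last batch of the epoch if there is none. Say that $i$ *wins* a window $I$ if $\sum_{b\in I}z_b(i)\ge2\lambda H$.

**Lemma 7.** W.o.p., $i$ wins fewer than $N_0=\lceil\lambda n/Q\rceil$ windows that end before $b^*$.

*Proof.* Condition on the history before the epoch and on the adversary's coins. Implement each draw by giving every scout an independent standard exponential variable, and choosing the smallest ratio of that variable to its weight.

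Consider the reduced run that deletes all non-dummy scouts with arm $i$ and keeps all other randomness. The adversary does not see reads, so an undrawn scout affects nothing. The two runs therefore agree until a deleted scout is drawn. In particular, they agree before $b^*$.

Suppose the conclusion fails and (9) holds. Then the first $N_0$ windows won by $i$ in the reduced run, ordered by end time, are also won in the real run. None contains a deleted scout, because that scout's score would violate (9).

These windows are determined by the reduced run. The numbers of deleted scouts in them are independent $\mathrm{Poisson}(Q/n)$ variables, independent of that run. All are zero with probability $e^{-N_0Q/n}\le e^{-\lambda}$. ∎

### Regret

Scan the batches before $b^*$, and cut whenever the sum of $z_b(i)$ since the previous cut reaches $2\lambda^2H$. Each completed piece has sum at most $2\lambda^2H+2H$. It is a disjoint union of at most $\lambda$ windows, so it contains a window that $i$ wins. Lemma 7 therefore gives
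$$\sum_{b\le b^*}z_b(i)\le(N_0+1)(2\lambda^2H+2H)=\widetilde O(nH/Q).$$

By the first bound in (8), $G_b(i)-Y_b-4\varepsilon d\le X_b(i)+\theta$. Consequently
$$G_b(i)-Y_b\le4\varepsilon d+z_b(i)+(X_b(i)-H)_+.$$
Sum over $b\le b^*$ and apply Lemma 5:
$$\sum_{b\le b^*}(G_b(i)-Y_b)\le4\varepsilon Kd+\widetilde O(nH/Q).$$

By Lemma 3, the playing master loses at most $\theta+\varepsilon Kd$ to the batch learner through $b^*$. Afterwards it loses at most $6\lambda/(\rho o)+\varepsilon Kd$ to the permanent option $i$. Since $1/o\le n/Q$ and $H=\widetilde O(1/\varepsilon)$, this proves (3). Together with Section 5, it completes the proof of Theorem 1(b). ∎

## 7. Scope

The lower bound loses no logarithmic factors, and holds even if the learner has a free read-only random string. The logarithmic factors in the upper bound are large and have not been optimized. Both algorithms use the known batch boundaries, and Section 6 uses the secrecy of extra reads. We do not determine the regret in the narrow range $cn<S<n\operatorname{polylog}(nT)$, across which the dependence on $k$ disappears.
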